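\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\dv}{\nabla\cdot}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title[Flows in Porous Media with Measure Data]{The Critical Exponent $p=4$ for Uniqueness of Nonlinear Flows in Porous Media with Measure Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

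\begin{abstract}
Nonlinear filtration laws, such as the generalized Forchheimer equations, lead to equations of $p$-Laplace type for the pressure, and concentrated sources lead to data that are measures. We determine when the standard strong monotonicity and continuity conditions make the pressure unique. For $1<p\le4$, the steady problem has exactly one solution for every finite signed measure, with flux or Dirichlet boundary condition. The solution depends continuously on the measure in the weak-$*$ topology and on the filtration law. The coefficients are only measurable and no homogeneity is assumed. For $4<p<n$, we construct a variational operator of the same class with two positive renormalized solutions for one Dirac mass. The evolution equation has the same threshold in every dimension $n\ge2$: its fundamental solution is unique for $2<p\le4$, and need not be unique for $p>4$. The proofs combine logarithmic estimates, a blow-up argument, compensated compactness and a Koch-type laminate.
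\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Darcy's law makes the velocity of a fluid in a porous medium proportional to the pressure gradient. Measurements depart from it at high speeds, where Forchheimer's laws are used, and at very low speeds, where pre-Darcy power laws are used (cf. \cite{ABHI,CHIK}). For a slightly compressible fluid, each of these laws gives an equation
\begin{equation}\label{evol}
u_t-\dv A(x,t,\nabla u)=\mu
\end{equation}
for the pressure $u$, in which $A$ grows like $|\nabla u|^{p-1}$. Hoang, Kieu and Phan \cite{HKP} studied generalized Forchheimer flows with a bounded boundary flux. Under a restriction on the degree of the Forchheimer polynomial, they proved that the pressure depends continuously on the flux and on the coefficients. Dirichlet data and heterogeneous media were treated in \cite{HK,CH}. These stability results rest on a strong monotonicity property of $A$. In applications the fluid enters through wells, which are modeled by measures on points or curves. The solutions then have infinite energy, and one has to ask whether monotonicity still determines the flow.

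This is the uniqueness problem for equations with measure data. Existence goes back to Boccardo and Gallou\"et \cite{BG}. Distributional solutions are not unique even for linear equations \cite{Serrin}, so one works with limits of approximations, or with the renormalized solutions of Dal Maso, Murat, Orsina and Prignet \cite{DMOP}. For steady flows, uniqueness is known for linear operators, for measures that vanish on sets of zero capacity \cite{B6,BGO}, for $p\ge n$ \cite{GIS,DHM}, and for pairs of solutions whose difference is suitably small near the singular set \cite[Section 10]{DMOP}. For the $p$-Laplacian itself and a Dirac mass, see \cite{KV} and, for the evolution equation, \cite{KaVa}. The regularity theory under the structure conditions used here is highly developed (see \cite{DKM} and the references there). To our knowledge, the uniqueness problem under these conditions has remained open, in both the elliptic and the parabolic case (cf. \cite{DMOP,BVN,PS}).

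In this paper we show that the answer changes at $p=4$. For $1<p\le4$, steady solutions are unique for all finite signed measures and are stable under weak-$*$ convergence. This includes every Forchheimer polynomial, whatever its degree. For $4<p<n$, uniqueness fails, already for positive renormalized solutions with a Dirac mass. Together with the known results for $p\ge n$, this settles the steady problem in this class of operators. For \eqref{evol} with $p>2$ and $n\ge2$, the fundamental solution is unique for all operators of the class if and only if $p\le4$.

The threshold arises as follows. If $z=u_1-u_2$ is the difference of two distinct solutions, then $z^+$ and $z^-$ are fed by the same singular source. Near this source the regions $\{z>0\}$ and $\{z<0\}$ exchange almost no fluid, and a logarithmic estimate in the spirit of Moser \cite{Moser} bounds the integral of $|\nabla u_1|^{p-2}|\nabla\log|z||^2$. For $2\le p\le4$, this controls the Jacobian $\nabla u_1\wedge\nabla\log|z|$, which is stable under weak convergence \cite{Murat}. In the limit, $z$ cannot change sign along a level surface of the pressure, so one of the two regions is cut off from the source. For $p>4$, the regions can be separated by an insulating wall shaped like a Koch curve, along which the pressure varies although its gradient is very small. This recalls Whitney's function that is not constant on a connected critical set \cite{Whitney}. We build the wall by convex integration with laminates, a method developed for other questions on elliptic equations in \cite{MS,AFS,CT}.

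Two questions are not settled here. We do not treat \eqref{evol} with an arbitrary space-time measure. Also, our counterexamples have discontinuous coefficients and are not homogeneous, so they say nothing about the $p$-Laplacian itself for $p>4$.

The plan of the paper is the following. Section \ref{prelim} contains the structure conditions, the notion of solution and the basic tools. In section \ref{est}, we attach a defect measure to two solutions and estimate their difference near it. In section \ref{uniq}, we prove uniqueness and continuous dependence for steady flows (Theorems \ref{main} and \ref{stab}) and uniqueness of the fundamental solution (Theorem \ref{fund}). In section \ref{non}, we construct the counterexamples (Theorems \ref{nonsteady} and \ref{nonfund}). Two auxiliary constructions are in the Appendix.

\section{Preliminaries}\label{prelim}

Throughout, $n\ge2$, $1<p<\infty$ and $p'=p/(p-1)$. The letter $p$ is the growth exponent, and the pressure is denoted by $u$. A Carath\'eodory field $A(x,y)$, or $A(x,t,y)$, satisfies the \textbf{Structure Condition} if $A(x,0)=0$ and there are $c_0,c_1>0$ and $\kappa\in[0,1]$ such that, for a.e. $x$ and all $y,y'\in\R^n$,
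\begin{equation}\label{SC}\tag{\textbf{SC}}
\begin{aligned}
(A(x,y)-A(x,y'))\cdot(y-y')&\ge c_0(\kappa+|y|+|y'|)^{p-2}|y-y'|^2,\\
|A(x,y)-A(x,y')|&\le c_1(\kappa+|y|+|y'|)^{p-2}|y-y'|.
\end{aligned}
\end{equation}

The generalized Forchheimer law $g(|\mathbf v|)\mathbf v=-\nabla u$, with $g(r)=a_0+a_1r^{\alpha_1}+\dots+a_Nr^{\alpha_N}$, gives $A(y)=K(|y|)y$. Put $a=\alpha_N/(1+\alpha_N)$. By \cite[Section 2]{HKP}, $K(r)$ is comparable to $(1+r)^{-a}$ and $-aK\le rK'\le0$. Hence \eqref{SC} holds with $p=2-a\in(1,2)$ and $\kappa=1$. The constants are uniform when $a_0,a_N$ are bounded below and all $a_j\ge0$ are bounded above. The power law $g(r)=r^{-\alpha}$, $0<\alpha<1$, gives $p=(2-\alpha)/(1-\alpha)>2$ and $\kappa=0$. For this law, $p=4$ corresponds to $\alpha=2/3$.

Let $U\subset\R^n$ be a bounded, connected Lipschitz domain with boundary $\Gamma$, and let $\mu$ be a finite signed measure on $\bar U$. We study
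\begin{equation}\label{steady}
-\dv A(x,\nabla u)=\mu .
\end{equation}
For the \emph{Dirichlet problem}, put $V=W^{1,p}_0(U)$. For the \emph{flux problem}, put $V=W^{1,p}(U)$ and assume $\mu(\bar U)=0$; the part of $\mu$ on $\Gamma$ is then the inflow. If $\psi$ is the outward flux, the choice $\mu=|U|^{-1}\psi(\Gamma)\,dx-\psi$ gives the steady states of the problem for the shifted pressure in \cite{HKP}.

Let $T_k(r)=\max\{-k,\min\{r,k\}\}$. As in \cite{B6}, $\nabla u$ is defined by $\nabla u=\nabla T_ku$ on $\{|u|<k\}$.

\begin{definition}\label{sol}
A measurable, a.e. finite function $u$ is a \emph{solution} of \eqref{steady} if $T_ku\in V$ for all $k>0$, $A(x,\nabla u)\in L^1(U)$,
\[
\int_UA(x,\nabla u)\cdot\nabla\varphi\,dx=\int_{\bar U}\varphi\,d\mu\quad\text{for all Lipschitz }\varphi\in V,
\]
and there is $M$ such that
\begin{equation}\label{trunc}
\Big|\int_UA(x,\nabla T_ku)\cdot\nabla\varphi\,dx\Big|\le M\|\varphi\|_{L^\infty}\quad\text{for all }k>0,\ \varphi\in V\cap L^\infty(U).
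\end{equation}
\end{definition}

Renormalized solutions have these properties, by \cite[Definition 2.29 and Theorem 2.33]{DMOP}. So do weak solutions with a bounded right-hand side $f$, with $M=2\|f\|_{L^1}$. Indeed, let $h$ be a trapezoidal approximation of $\one_{[-k,k]}$. Testing with $(1-h(u))\operatorname{sign}u$ gives $\int|h'(u)|A\cdot\nabla u\le\|f\|_{L^1}$, and testing with $h(u)\varphi$ then gives \eqref{trunc}.

\begin{notation}
We write $a\simeq b$ if $a$ and $b$ are comparable. We fix a smooth non-increasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. The letter $\zeta$ denotes a non-negative smooth function with compact support. We also fix $\gamma>0$ so small that
\[
s:=(1+\gamma)(p-1)<s^*:=\frac{n}{n-1}(p-1-\gamma).
\]
\end{notation}

Taking $\varphi=T_ku$ in \eqref{trunc} and summing over dyadic levels, we get
\begin{equation}\label{apriori}
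\int_{\{|u|<k\}}|\nabla u|^p\le Ck,\qquad \int_U\frac{k^\gamma|\nabla u|^p}{(k+|u|)^{1+\gamma}}\le C\qquad(k\ge1).
\end{equation}
In the flux problem, normalize $u$ to have median zero. Sobolev's inequality for $(1+|u|)^{(p-1-\gamma)/p}$ bounds $\int|u|^{s^*}$. Since $s<s^*$, H\"older's inequality then bounds $|\nabla u|^{p-1}$ in $L^r(U)$ for some $r>1$.

The next lemma uses the argument of Boccardo and Murat \cite{BM}. It shows that Definition \ref{sol} also covers all limits of approximations with data bounded in $L^1$.

\begin{lemma}\label{compact}
Let $A_j$ satisfy \eqref{SC} with fixed constants, and let $A_j(x,y)\to A(x,y)$ for a.e. $x$ and all $y$. Let $\mu_j\to\mu$ weakly-$*$ on $\bar U$. Let $u_j$ be corresponding solutions with a common $M$, and with median zero in the flux problem. Along a subsequence, $u_j\to u$ and $\nabla u_j\to\nabla u$ a.e., $A_j(x,\nabla u_j)\to A(x,\nabla u)$ in $L^1(U)$, and $u$ is a solution of \eqref{steady} with the same $M$.
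\end{lemma}

\begin{proof}
By \eqref{apriori}, we may assume that $u_j\to u$ a.e. and $v_j=T_ku_j\rightharpoonup v=T_ku$ in $V$. With $\varphi=T_\delta(v_j-v)$, which tends weakly to zero, \eqref{trunc} gives
\[
\limsup_{j\to\infty}\int_{\{|v_j-v|<\delta\}}(A_j(x,\nabla v_j)-A_j(x,\nabla v))\cdot\nabla(v_j-v)\le M\delta .
\]
Since $\delta$ and $k$ are arbitrary, \eqref{SC} shows that $\nabla u_j\to\nabla u$ in measure. The fluxes are equi-integrable, so they converge in $L^1$. Finally, \eqref{trunc} passes to the limit by weak convergence in $L^{p'}$.
\end{proof}

We say that $w\ge0$ has the \emph{weak Harnack property} in an open set if
\begin{equation}\label{WH}
\Big(\frac1{|B|}\int_Bw^{s^*}\Big)^{1/s^*}\le C\essinf_Bw
\end{equation}
for all balls $B$ such that $2B$ lies in the set. This property passes to sums and, if $C$ is fixed, to a.e. limits.

\begin{lemma}[cf. \cite{Trudinger}, Theorem 1.2]\label{harnack}
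Let $v\ge0$ be a bounded weak supersolution of $-\dv A(x,\nabla v)+v^{p-1}=0$ in a ball of radius at most $4$. Then $v+\kappa$ has the weak Harnack property, with $C=C(n,p,\gamma,c_0,c_1)$.
\end{lemma}

The boundary is handled by reflection. Near a point of $\Gamma$, flatten $\Gamma$ by a bi-Lipschitz map with Jacobian one. Extend $u$ and $\mu$ evenly in the flux problem, and oddly in the Dirichlet problem. In the latter case use the field $-A(x,-y)$ on the reflected side. The result is a distributional solution of an equation \eqref{steady} in a ball, with a field that satisfies \eqref{SC}. The field and the measure do not depend on $u$. Such balls, and balls inside $U$, will be called \emph{charts}; we take their radii to be at most $1$.

\begin{lemma}\label{majorant}
Let $u_1,u_2$ be solutions. There is an a.e. finite function $w\ge1+|u_1|+|u_2|$ with $\int_U|\nabla T_kw|^p\le Ck$ for $k\ge1$, whose even extension has the weak Harnack property in every chart.
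\end{lemma}

\begin{proof}
Let $v=T_ju_1$. The monotone, coercive problem
\[
-\dv A(x,\nabla w_j)+|w_j|^{p-2}w_j=f_j:=j\,((v-w_j)^+)^{p-1}
\]
with zero flux has a solution $w_j\in W^{1,p}(U)$, and $0\le w_j\le j$. Test with $\delta^{-1}T_\delta((v-w_j)^+)\in V$ and let $\delta\to0$. Monotonicity and \eqref{trunc} give $\|f_j\|_{L^1}\le M+\int|u_1|^{p-1}$. Testing with $1$ and $T_kw_j$ now gives $\int w_j^{p-1}\le C$ and $\int|\nabla T_kw_j|^p\le Ck$. Hence a subsequence converges a.e., and its limit is at least $u_1$ because $f_j$ is bounded in $L^1$. Lemma \ref{harnack} applies to the even extension of $w_j$. Repeat this for $u_2$ and, with the field $-A(x,-y)$, for $-u_1$ and $-u_2$. Let $w$ be the sum of $1+4\kappa$ and the four limits.
\end{proof}

\section{Estimates for the difference of two solutions}\label{est}

In this section $p$ is arbitrary. Let $u_1,u_2$ be solutions of \eqref{steady} with the same $\mu$, and let $w$ be given by Lemma \ref{majorant}. We work in a chart $\cO$. Constants may depend on $u_1$, $u_2$ and the cut-off functions. Put
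\begin{gather*}
\sigma_i=A(x,\nabla u_i),\qquad z=u_1-u_2,\qquad \tau=\sigma_1-\sigma_2,\qquad e=\tau\cdot\nabla z,\\
\rho=1+|u_1|+|u_2|,\qquad D=\kappa+|\nabla u_1|+|\nabla u_2|,\qquad G=D+|\nabla w|,\qquad q=\min\{p,2\}.
\end{gather*}
Then $\dv\tau=0$ in $\cO$. By \eqref{SC},
\begin{equation}\label{point}
e\simeq D^{p-2}|\nabla z|^2,\qquad |\tau|\le Ce^{1/2}D^{p/2-1},\qquad |\tau|\le Ce^{1/q'}D^{p/q-1}.
\end{equation}
The last inequality also holds with $\sigma_i$ and $\sigma_i\cdot\nabla u_i$ in place of $\tau$ and $e$. By \eqref{apriori} and Lemma \ref{majorant},
\begin{equation}\label{levels}
\int_{\{\rho<k\}}D^p+\int_{\{w<k\}}G^p\le Ck\qquad(k\ge1).
\end{equation}

\subsection{The defect measure}

Let $X(w)$ be the space of bounded, compactly supported $\varphi\in W^{1,p}(\cO)$ with $\int|\nabla\varphi|^pw^s<\infty$. Denote mollification at scale $r$ by $\varphi^{(r)}$. By \eqref{WH}, $(w^s)^{(r)}\le Cw^s$ on compact sets for small $r$. Jensen's inequality then shows that mollification is uniformly bounded in $L^p(w^sdx)$, so $\nabla\varphi^{(r)}\to\nabla\varphi$ in this space. By \eqref{levels}, $\sigma_i$ belongs to the dual space $L^{p'}(w^{-1-\gamma}dx)$. Therefore
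\begin{equation}\label{test}
\int\tau\cdot\nabla\varphi=0,\qquad \int\sigma_i\cdot\nabla\varphi=\lim_{r\to0}\int\varphi^{(r)}d\mu\qquad\text{for }\varphi\in X(w).
\end{equation}

Let $O_\Lambda$ be the open set of points $x$ such that $\essinf_{B_r(x)}w>\Lambda$ for some $r$. As $\Lambda\to\infty$, these sets decrease to a Lebesgue null set $\Sigma$. Let $\mu_0$ be the restriction of $|\mu|$ to $\cO\setminus\Sigma$.

\begin{lemma}\label{renorm}
For $k,R\ge1$,
\begin{equation}\label{cut}
\int_{\{|z|<k\}}\zeta e\le Ck,\qquad \frac1R\int_{\{|z|<k,\ w<2R\}}\zeta|\tau||\nabla w|\le C\Big(\frac kR\Big)^{1/q'}.
\end{equation}
If $\beta$ is Lipschitz with compact support, then, in the sense of distributions,
\begin{equation}\label{chain}
\dv(\beta(z)\tau)=\beta'(z)e,\qquad \big|\dv(\beta(u_i)\sigma_i)-\beta'(u_i)\sigma_i\cdot\nabla u_i\big|\le\|\beta\|_{L^\infty}\,\mu_0 .
\end{equation}
\end{lemma}

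\begin{proof}
Take $\varphi=\zeta T_k(z)\chi(w/R)$ in \eqref{test}. By \eqref{levels}, the terms with $\nabla\zeta$ and $\nabla w$ are at most $Ck$. Letting $R\to\infty$ gives the first bound in \eqref{cut}. The second follows from it, \eqref{point}, \eqref{levels} and H\"older's inequality. By \eqref{apriori}, it also holds for $(u_i,\sigma_i)$ in place of $(z,\tau)$.

Next take $\varphi=\zeta\beta(z)\chi(w/R)$ and $\varphi=\zeta\beta(u_i)\chi(w/R)$. These functions vanish near every point of $\Sigma$, so the limit in \eqref{test} is at most $\|\beta\|_{L^\infty}\int\zeta\,d\mu_0$ in absolute value. The terms with $\nabla w$ tend to zero as $R\to\infty$, by \eqref{cut}. This proves \eqref{chain}.
\end{proof}

\begin{lemma}\label{defect}
There is a non-negative Radon measure $\lambda$ on $\cO$, concentrated on $\Sigma$, such that
\begin{equation}\label{lam}
\lambda=\beta'(z)e-\dv(\beta(z)\tau)
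\end{equation}
for every Lipschitz $\beta$ that is constant near $\pm\infty$ and has $\beta(+\infty)-\beta(-\infty)=1$.
\end{lemma}

\begin{proof}
The right-hand side does not depend on $\beta$, by \eqref{chain} and $\dv\tau=0$. Take $\beta_k=1-\chi(\cdot/k)$. Since $\beta_k(z)\tau\to0$ in $L^1$, we get $\lambda=\lim_k\beta_k'(z)e\ge0$.

Let $\varphi=\zeta\chi(w/R)$ and $k>2R$. Both $\beta_k(z)$ and $\beta_k'(z)$ vanish on $\{w\le2R\}$. Hence
\[
\int\varphi^{(r)}d\lambda=\int\beta_k'(z)e\,\varphi^{(r)}+\int\beta_k(z)\tau\cdot\nabla\varphi^{(r)}\to0\quad\text{as }r\to0 .
\]
If $x\notin O_\Lambda$, then \eqref{WH} gives $(w^s)^{(r)}(x)\le C\Lambda^s$ for small $r$. For $R/\Lambda$ large, this implies $\liminf_{r\to0}\varphi^{(r)}(x)\ge\zeta(x)/2$. Fatou's lemma yields $\lambda(\cO\setminus O_\Lambda)=0$.
\end{proof}

\subsection{Estimates at high levels}

The following two estimates say that little energy is spent where $z$ is small compared with the solutions.

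\begin{lemma}\label{loglem}
Given $\zeta$, there is $C_*$ with the following property. For all $\delta,\eps\in(0,1)$, there are arbitrarily large $\Lambda$ such that
\begin{gather}
\int_{\{\delta\Lambda<|z|<2\delta\Lambda,\ w\ge\Lambda\}}\zeta\,\frac{e}{\delta^{1+1/q'}\Lambda}\le C_*,\label{flux}\\
\int\zeta\min\Big\{\frac\rho\Lambda,\frac\Lambda\rho\Big\}\frac{\rho\,e}{z^2+\eps^2\rho^2}\le C_*.\label{log}
\end{gather}
\end{lemma}

\begin{proof}
The two test functions below are bounded and vanish for large $|z|$. We multiply them by $\chi(w/R')$, insert them in \eqref{test}, and let $R'\to\infty$ using \eqref{cut}.

Let $\beta$ be the odd, piecewise linear function that equals $1$ on $[1,\delta\Lambda]$ and $0$ on $[2\delta\Lambda,\infty)$. Testing with $\zeta\beta(z)(1-\chi(2w/\Lambda))$ and using \eqref{cut}, we get
\[
\frac1{\delta\Lambda}\int_{\{\delta\Lambda<|z|<2\delta\Lambda,\ w\ge\Lambda\}}\zeta e
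\le\int_{\{w>\Lambda/2\}}\big(\zeta e\one_{\{|z|<1\}}+|\tau||\nabla\zeta|\big)+C\delta^{1/q'}.
\]
The integral on the right tends to zero. So \eqref{flux} holds for all large $\Lambda$.

Put $h=z/\rho$, and test with $\zeta\eps^{-1}\arctan(h/\eps)\chi(\rho/R)$, where $R\ge2$. By \eqref{levels},
\[
\int\zeta\chi(\rho/R)\,\frac{e-h\,\tau\cdot\nabla\rho}{\rho\,(h^2+\eps^2)}\le C_\eps .
\]
By \eqref{point}, $|h\,\tau\cdot\nabla\rho|\le e/2+Ch^2D^p$. Therefore
\begin{equation}\label{logR}
\int_{\{\rho<R\}}\zeta\frac{\rho\,e}{z^2+\eps^2\rho^2}\le C_\eps+C\int_{\{\rho<2R\}}\frac{D^p}\rho\le C_\eps+C\log R,
\end{equation}
with $C$ independent of $\eps$. Integrate the left-hand side of \eqref{log} over $\sqrt R<\Lambda<R$ against $d\Lambda/\Lambda$. The integrated weight is at most $2\min\{1,R/\rho\}$. By \eqref{logR} at the levels $2^lR$, the result is at most $C_\eps+C\log R$. For large $R$, some $\Lambda>\sqrt R$ thus satisfies \eqref{log}.
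\end{proof}

\subsection{Estimates for rescaled solutions}

Define the locally finite measure
\[
m=\mu_0+\Big(e\one_{\{|z|<1\}}+\sum_{i=1,2}\sigma_i\cdot\nabla u_i\one_{\{|u_i|<1\}}\Big)dx .
\]
Note that $m(\Sigma)=0$. By the \emph{rescaling} to a ball $B_r(x_0)$ and a level $\Lambda$, we mean the following. The functions $u_i,z,\rho,w$ are evaluated at $x_0+rx$ and divided by $\Lambda$. Fluxes are multiplied by $(r/\Lambda)^{p-1}$. The measures $\mu,\lambda,m$ are transported and multiplied by $\Lambda^{1-p}r^{p-n}$. Then \eqref{SC} holds with the same $c_0,c_1$ and with $\kappa r/\Lambda$ in place of $\kappa$. The relations \eqref{point}, \eqref{chain} and \eqref{lam} are unchanged.

\begin{proposition}\label{select}
Suppose $\lambda\ne0$. There are $\eps_j\to0$ and rescalings with $r_j\to0$, $\Lambda_j\to\infty$, such that the rescaled quantities satisfy
\begin{gather}
\lambda_j(B_1)\ge c>0,\qquad m_j(B_4)\to0,\label{s1}\\
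\int_{B_4}\rho_j^{s^*}+\sum_{i=1,2}\int_{B_4}\frac{|\nabla u_{ij}|^p}{(1+|u_{ij}|)^{1+\gamma}}\le C,\label{s2}\\
\int_{B_4}\frac{\min\{\rho_j,1\}^2\,e_j}{z_j^2+\eps_j^2\rho_j^2}\le C.\label{s3}
\end{gather}
\end{proposition}

\begin{proof}
Fix a compact set $F\subset\Sigma$ with $\lambda(F)>0$, and $\zeta$ equal to $1$ near $F$. Let $\delta,\eps\in(0,1)$, and take a large $\Lambda$ from Lemma \ref{loglem}. Let $\mathcal M$ be the sum of $\eps^{-1}\zeta m$, the two integrands in \eqref{flux} and \eqref{log}, and the density
\[
\sum_{f\in\{u_1,u_2,w\}}\frac{\Lambda^\gamma(\kappa+|\nabla f|)^p}{(\Lambda+|f|)^{1+\gamma}}.
\]
Since $m(\Sigma)=0$, for large $\Lambda$ we have $\mathcal M(O_\Lambda)\le C$, with $C$ independent of $\delta$ and $\eps$.

Cover $F$ by balls $B=B_r(x)$ with $x\in F$ and $r=\operatorname{dist}(x,\R^n\setminus O_\Lambda)/8$, such that the balls $\frac15B$ are disjoint. The balls $4B$ lie in $O_\Lambda$ and have bounded overlap. Their radii tend to zero as $\Lambda\to\infty$. Hence one of them satisfies
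\[
\lambda(B)>0,\qquad \mathcal M(4B)\le N\lambda(B),
\]
with $N$ independent of $\delta,\eps,\Lambda$. Moreover, $w\ge\Lambda$ on $4B$ and $\essinf_{9B}w\le\Lambda$.

Rescale to $B$ and $\Lambda$, keep the same letters, and put $\lambda_0=\lambda(B_1)$. The measure $\mathcal M$ scales like $\lambda$. Using \eqref{WH}, we have
\[
w\ge1\text{ on }B_4,\qquad \int_{B_4}w^{s^*}\le C,\qquad \int_{B_4}G^pw^{-1-\gamma}\le C\lambda_0 .
\]
Fix $\delta$ with $N\delta^{1/q'}\le1/2$. It suffices to prove that $c\le\lambda_0\le C$ uniformly in $\eps$; the proposition then follows by taking $\eps=\eps_j\to0$.

By symmetry, assume that $z\le0$ on at least half of $B_2$. Let $H=B_2\cap\{z>\delta\}$. Apply \eqref{lam}, with $\beta$ rising linearly from $0$ to $1$ on $[\delta,2\delta]$, to a cut-off function between $B_1$ and $B_2$. This gives
\[
\lambda_0\le N\delta^{1/q'}\lambda_0+C\int_HG^{p-1}\le\frac{\lambda_0}2+C\lambda_0^{1/p'}\Big(\int_Hw^s\Big)^{1/p}.
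\]
Hence $\lambda_0\le C\int_Hw^s\le C$. Next choose a constant $R$ such that $w\le R$ on at least three quarters of $B_2$. With $\alpha=(p-1-\gamma)/p$, put
\[
f=\min\{z^+/\delta,1\}\,\chi(w/2R)+(w^\alpha-R^\alpha)^+ .
\]
Then $f$ vanishes on a quarter of $B_2$, $f\ge cw^\alpha$ on $H$, and $|\nabla f|^p\le CG^pw^{-1-\gamma}$. By the Sobolev--Poincar\'e inequality,
\[
\lambda_0\le C\int_Hw^{s^*}\le C\int_{B_2}f^{pn/(n-1)}\le C\lambda_0^{n/(n-1)} .
\]
Since $\lambda_0>0$, this gives $\lambda_0\ge c$.
\end{proof}

By \eqref{s2}, the truncations of $u_{ij}$ are bounded in $W^{1,p}(B_4)$ and the $\tau_j$ are equi-integrable. Passing to a subsequence, we have $u_{ij}\to\hat u_i$ a.e. and $\tau_j\rightharpoonup\hat\tau$ in $L^1(B_4)$. Put $\hat z=\hat u_1-\hat u_2$ and $\hat\rho=|\hat u_1|+|\hat u_2|$. By lower semicontinuity,
\begin{equation}\label{limbound}
\int_{B_4}\frac{|\nabla\hat u_1|^p+|\nabla\hat u_2|^p+|\hat\tau|^{p'}}{(1+\hat\rho)^{1+\gamma}}<\infty,\qquad\text{and}\qquad\dv\hat\tau=0 .
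\end{equation}
We do not need the limits to solve an equation that satisfies \eqref{SC}.

\begin{proposition}\label{limit}
\textup{(i)} The distribution $\hat\lambda=-\dv(\one_{\{\hat z>0\}}\hat\tau)$ is a non-negative measure, and $\hat\lambda(\bar B_1)>0$.

\textup{(ii)} The function $\hat\rho$ has the weak Harnack property in $B_4$, and $\essinf_{B_2}\hat\rho>0$.
\end{proposition}

\begin{proof}
(i) Let $\beta_j$ rise linearly from $0$ to $1$ on $[0,1/\Lambda_j]$. Then $\beta_j'(z_j)e_j\le m_j$. By \eqref{lam} and \eqref{s1}, $\lambda_j+\dv(\beta_j(z_j)\tau_j)\to0$. In particular, $\lambda_j$ is locally bounded. Applying \eqref{lam} with $\beta=T_\delta/2\delta$ gives $\int_{\{|z_j|<\delta\}}\zeta e_j\le C\delta$. By \eqref{point},
\[
\int_{\{|z_j|<\delta,\ \rho_j<R\}}\zeta|\tau_j|\le C_R\,\delta^{1/q'}.
\]
With equi-integrability, this shows that $\int_{\{\hat z=0\}}\zeta|\tau_j|\to0$. Hence $\beta_j(z_j)\tau_j\rightharpoonup\one_{\{\hat z>0\}}\hat\tau$ and $\lambda_j\to\hat\lambda$. Now (i) follows from \eqref{s1}.

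(ii) Fix $k$ and put $v_j=T_k(u_{1j}^+)$. In the second relation of \eqref{chain}, take $\beta$ equal to $\beta_j$ on $(-\infty,k]$ and falling to $0$ on $[k,k+\delta]$. The falling part has a favorable sign, so we may let $\delta\to0$. Also, $\sigma_{1j}\one_{\{|u_{1j}|<1/\Lambda_j\}}\to0$ in $L^{p'}$, by \eqref{s1}. Thus
\[
\int_{B_4}A_j(x,\nabla v_j)\cdot\nabla\varphi\ge-o(1)\big(\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^p}\big)
\quad\text{for }0\le\varphi\in W^{1,p}_0(B_4)\cap L^\infty .
\]
Let $v_j'$ solve the obstacle problem for $A_j$ with obstacle and boundary values $v_j$. It is a supersolution, $v_j\le v_j'\le k$, and $\int A_j(x,\nabla v_j')\cdot\nabla(v_j'-v_j)\le0$. In particular, it is bounded in $W^{1,p}$. Taking $\varphi=v_j'-v_j$ and using \eqref{SC}, we find that $v_j'-v_j\to0$ in $W^{1,p}$.

By Lemma \ref{harnack}, $T_k(\hat u_1^+)$ satisfies \eqref{WH} with a constant independent of $k$. Hence so does $\hat u_1^+$. The same argument applies to $\hat u_1^-$ and $\hat u_2^\pm$, so $\hat\rho$ satisfies \eqref{WH}. By (i), $\hat\rho$ does not vanish identically in $B_2$. Its infimum there is therefore positive.
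\end{proof}

\section{Uniqueness and dependence on the data for $p\le4$}\label{uniq}

\subsection{Results for steady flows}

We show that the limit found in Proposition \ref{limit} cannot exist when $p\le4$. For $l\in\mathbb N$, put $S_l(r)=1-\chi(2^lr)$. Then $S_l\to\one_{(0,\infty)}$, and $S_l'$ is supported in $[2^{-l},2^{1-l}]$.

\begin{proposition}\label{vanish}
If $1<p\le4$, then $\lambda=0$.
\end{proposition}

\begin{proof}
Suppose $\lambda\ne0$, and take the sequence of Proposition \ref{select}. By \eqref{s3} and a diagonal argument, we may assume that the limits
\begin{equation}\label{ell}
\ell_R(l)=\lim_{j\to\infty}4^l\int_{\{2^{-l}<z_j<2^{1-l},\ 1/(2R)<\rho_j<2R\}}e_j
\end{equation}
exist for all positive integers $l,R$. Since $\eps_j\to0$, \eqref{s3} gives $\sum_l\ell_R(l)<\infty$. Hence $\ell_R(l)\to0$ as $l\to\infty$.

We work in $B_2$. Put $\chi_R(r)=\chi(r/R)(1-\chi(2Rr))$ and $\psi_R=\chi_R(\hat\rho)$. For large $R$, Proposition \ref{limit}(ii) gives $\psi_R=\chi(\hat\rho/R)$. By \eqref{limbound},
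\begin{equation}\label{psi}
\psi_R\to1\text{ a.e.},\qquad \|\nabla\psi_R\|_{L^p}^p\le CR^{1+\gamma-p}\to0\qquad\text{as }R\to\infty .
\end{equation}
Let $E=\{\hat z>0\}$.

\smallskip
\noindent\emph{Case 1: $p\le2$.} By \eqref{point}, $|\nabla z_j|^p\le Ce_j^{p/2}D_j^{p(2-p)/2}$. H\"older's inequality and lower semicontinuity give $\|\psi_R\nabla S_l(\hat z)\|_{L^p}\le C_R\,\ell_R(l)^{1/2}$. Letting $l\to\infty$, we obtain $\nabla(\psi_R\one_E)=\one_E\nabla\psi_R$. By \eqref{psi}, $\one_E$ is constant in $B_2$. Since $\dv\hat\tau=0$, this gives $\hat\lambda=0$ in $B_2$, contrary to Proposition \ref{limit}(i).

\smallskip
\noindent\emph{Case 2: $2<p\le4$.} The curl of $S_l(z_j)\nabla\chi_R(\rho_j)$ is $\nabla S_l(z_j)\wedge\nabla\chi_R(\rho_j)$. (Here $z_j$ may be replaced by the Sobolev function $T_{2R}u_{1j}-T_{2R}u_{2j}$.) By \eqref{point},
\begin{equation}\label{key}
|\nabla z_j\wedge\nabla\rho_j|\le Ce_j^{1/2}D_j^{(4-p)/2}.
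\end{equation}
Since $0\le4-p\le p$, the integral of $D_j^{4-p}$ over $\{\rho_j<2R\}$ is bounded. This is the only place where $p\le4$ is used. Thus the $L^1$-norm of the curl has upper limit at most $C_R\,\ell_R(l)^{1/2}$. Letting $j\to\infty$ and then $l\to\infty$, we find that $\one_E\nabla\psi_R$ is curl free.

Put $\theta_R=1-\psi_R$. There is $v_R\in W^{1,p}(B_2)$, with mean zero, such that
\begin{equation}\label{vR}
\nabla v_R=\one_E\nabla\theta_R,\qquad \nabla(\theta_R-v_R)=(1-\one_E)\nabla\theta_R .
\end{equation}
By \eqref{psi} and Poincar\'e's inequality, $v_R\to0$ and $\theta_R\to0$ in $L^p(B_2)$.

By Proposition \ref{limit} and \eqref{limbound}, the mollification argument that gave \eqref{test} applies in $B_2$ with the weight $\hat\rho$. For $\varphi\in X(\hat\rho)$, it gives
\[
I(\varphi):=\lim_{r\to0}\int\varphi^{(r)}d\hat\lambda=\int_E\hat\tau\cdot\nabla\varphi=-\int_{B_2\setminus E}\hat\tau\cdot\nabla\varphi .
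\]
The functional $I$ is linear and non-negative. Let $\zeta$ be supported in $B_2$.

First, $I(\zeta\psi_R)=0$. Indeed, $\int\hat\tau\cdot\nabla(\zeta\psi_RS_l(\hat z))=0$. The term in which the derivative falls on $S_l$ equals
\[
\lim_{j\to\infty}\int_{\{\hat\rho<2R\}}\zeta\chi_R(\rho_j)S_l'(z_j)\,\tau_j\cdot\nabla\hat z .
\]
By \eqref{point} and H\"older's inequality with exponents $2$, $2p/(p-2)$ and $p$, its absolute value is at most $C_R\,\ell_R(l)^{1/2}$. The remaining term tends to $I(\zeta\psi_R)$ as $l\to\infty$.

Second, put $\varphi_1=\min\{|v_R|,1\}$ and $\varphi_2=\min\{|\theta_R-v_R|,1\}$. Then $\theta_R\le\varphi_1+\varphi_2$. The gradients of $\varphi_1,\varphi_2$ vanish on $\{\hat\rho>2R\}$, so $\zeta\varphi_1,\zeta\varphi_2\in X(\hat\rho)$. By \eqref{vR}, $\nabla\varphi_1=0$ outside $E$ and $\nabla\varphi_2=0$ in $E$. Therefore
\[
\int\zeta\,d\hat\lambda=I(\zeta\theta_R)\le I(\zeta\varphi_1)+I(\zeta\varphi_2)
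=-\int_{B_2\setminus E}\varphi_1\,\hat\tau\cdot\nabla\zeta+\int_E\varphi_2\,\hat\tau\cdot\nabla\zeta .
\]
The right-hand side tends to zero as $R\to\infty$. This again contradicts Proposition \ref{limit}(i).
\end{proof}

\begin{theorem}\label{main}
Assume \eqref{SC} with $1<p\le4$, and let $\mu$ be a finite signed measure on $\bar U$. The Dirichlet problem for \eqref{steady} has exactly one solution. If $\mu(\bar U)=0$, the flux problem has a solution, which is unique up to an additive constant.
\end{theorem}

\begin{proof}
Approximate $\mu$ weakly-$*$ by bounded functions $f_j$ with $\|f_j\|_{L^1}\le|\mu|(\bar U)$, of mean zero in the flux problem. Lemma \ref{compact} gives a solution with $M=2|\mu|(\bar U)$.

Let $u_1,u_2$ be two solutions. By Proposition \ref{vanish} and \eqref{lam},
\[
\int_{\{|z|<k\}}\varphi\,e+\int T_k(z)\,\tau\cdot\nabla\varphi=0
\]
for every Lipschitz $\varphi$ with compact support in a chart. In a boundary chart take $\varphi$ even. Since $T_k$ is odd, the two halves of the chart contribute equally, so the identity holds with integrals over $U$. Summing over a partition of unity on $\bar U$ gives $\int_{\{|z|<k\}}e=0$. Hence $\nabla u_1=\nabla u_2$ a.e. By \eqref{levels}, the gradients of the functions $\chi(\rho/R)\arctan z\in V$ then tend to zero in $L^p(U)$. So $z$ is constant, and it is zero in the Dirichlet problem.
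\end{proof}

\begin{theorem}\label{stab}
Let $1<p\le4$. Let $A_j$ satisfy \eqref{SC} with fixed constants, let $A_j(x,y)\to A(x,y)$ for a.e. $x$ and all $y$, and let $\mu_j\to\mu$ weakly-$*$ on $\bar U$. Then the corresponding solutions of the Dirichlet problem, or of the flux problem, satisfy
\[
\nabla u_j\to\nabla u\ \text{ in measure},\qquad A_j(x,\nabla u_j)\to A(x,\nabla u)\ \text{ in }L^1(U).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{main} and its proof, we may take $M=2\sup_j|\mu_j|(\bar U)$ for all $j$. Lemma \ref{compact} applies to every subsequence, and Theorem \ref{main} identifies the limit.
\end{proof}

The positive and negative parts of $\mu_j$ are not required to converge separately. For Forchheimer flows we obtain the following.

\begin{corollary}
For a Forchheimer polynomial of any degree, and any finite measure $\psi$ on $\Gamma$ as boundary flux, the steady velocity field is unique. It depends continuously in $L^1(U)$ on $\psi$, with respect to weak-$*$ convergence, and on the coefficients of the polynomial.
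\end{corollary}

\subsection{Results for fundamental solutions}

Let $p>2$, $\kappa=0$ and $\vartheta=1/(n(p-2)+p)$. A \emph{fundamental solution} of mass $M$ is a continuous weak solution of
\begin{equation}\label{par}
u_t=\dv A(x,t,\nabla u)\quad\text{in }\R^n\times(0,\infty)
\end{equation}
such that, for some $C$,
\begin{equation}\label{FS}
\int u(x,t)\,dx=M,\qquad 0\le u(x,t)\le Ct^{-n\vartheta}\one_{\{|x|\le Ct^\vartheta\}}\qquad(t>0).
\end{equation}
Thus $u(t)\to M\delta_0$ as $t\to0$. The bounds in \eqref{FS} are those of Barenblatt's solution; for existence and pointwise estimates with measurable coefficients, see \cite{BRVV}. We use two known facts.

\begin{lemma}[cf. \cite{DB}, Chapter III, and \cite{DGV}, Chapter 4, Proposition 4.1]\label{known}
Let $u\ge0$ be a locally bounded weak solution of \eqref{par}.

\textup{(i)} $u$ is locally H\"older continuous, with estimates that depend only on $n,p,c_0,c_1$ and local bounds for $u$.

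\textup{(ii)} Given $\alpha\in(0,1)$, there are $c,T>0$, depending only on $\alpha,n,p,c_0,c_1$, with the following property. If $u(\cdot,t_0)\ge k$ on a fraction $\alpha$ of a ball $B$ of radius $r$, then $u\ge ck$ on $2B$ for $\frac12Tk^{2-p}r^p\le t-t_0\le Tk^{2-p}r^p$.
\end{lemma}

\begin{theorem}\label{fund}
Assume \eqref{SC} with $2<p\le4$, $\kappa=0$ and $n\ge2$. Two fundamental solutions of \eqref{par} with the same mass coincide.
\end{theorem}

\begin{proof}
Define $\sigma_i,z,\tau,e,D$ as in section \ref{est}, and now put $\rho=u_1+u_2$. The chain rules below are justified by Steklov averages. By monotonicity,
\begin{equation}\label{kato}
\dv(\one_{\{z>0\}}\tau)-\partial_tz^+\ge0,\qquad \iint_{\{|z|<\delta\}}e\le2M\delta .
\end{equation}
So $\int z^+(t)=\int z^-(t)$ is non-increasing. Let $m_0$ be its limit as $t\to0$. We must show that $m_0=0$.

\smallskip
\noindent\emph{Step 1: the logarithmic estimate.} Testing \eqref{par} with $\log(1+u_i/\delta)$, letting $\delta\to0$ and using \eqref{FS}, we get
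\[
\int_{t_*}^1\!\!\int\frac{|\nabla u_i|^p}{u_i}\le C+C\log\frac1{t_*}\qquad(0<t_*<1).
\]
Let $\Phi''(h)=(h^2+\eps^2)^{-1}$ and $\Phi(0)=\Phi'(0)=0$. With $h=z/(\rho+\delta)$,
\[
\frac d{dt}\int(\rho+\delta)\Phi(h)=-\int\frac{\Phi''(h)}{\rho+\delta}\big(\tau-h(\sigma_1+\sigma_2)\big)\cdot(\nabla z-h\nabla\rho).
\]
By \eqref{point}, the scalar product is at least $e/2-Ch^2D^p$. Also, $0\le(\rho+\delta)\Phi(h)\le C_\eps|z|$. Letting $\delta\to0$ gives
\[
\int_{t_*}^1\!\!\int\frac{\rho\,e}{z^2+\eps^2\rho^2}\le C_\eps+C\log\frac1{t_*}.
\]
Averaging over scales as in Lemma \ref{loglem}, we find $\eps_j\to0$ and $t_j\to0$ with
\begin{equation}\label{logt}
\int_0^1\!\!\int\min\Big\{\frac t{t_j},\frac{t_j}t\Big\}\frac{\rho\,e}{z^2+\eps_j^2\rho^2}\le C .
\end{equation}

\smallskip
\noindent\emph{Step 2: the limit.} The functions $u_{ij}=t_j^{n\vartheta}u_i(t_j^\vartheta x,t_jt)$ satisfy \eqref{FS} and solve equations with the same constants in \eqref{SC}. We use Lemma \ref{known}(i) and the energy estimate. Along a subsequence, $u_{ij}$ converges locally uniformly, and the gradients and fluxes converge weakly in $L^p_{loc}$ and $L^{p'}_{loc}$. Denote the limits by hats. Then $\int\hat z^\pm(t)=m_0$ for all $t>0$.

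The second part of \eqref{kato} shows, as in Proposition \ref{limit}(i), that $\tau_j\to0$ in $L^1_{loc}$ on $\{\hat z=0\}$. After rescaling, the mass of the measure in \eqref{kato} over any compact time interval tends to $m_0-m_0=0$. Hence
\begin{equation}\label{cont}
\partial_t\hat z^\pm=\pm\dv(\one_{\{\pm\hat z>0\}}\hat\tau).
\end{equation}

Let $P=\{\hat\rho>0\}$, an open set. Apply Lemma \ref{known}(ii) to $u_{ij}$, with suitably small $k$ and $r$. It shows that $(x,t)\in P$ implies $(x,t')\in P$ for all $t'>t$. By \eqref{FS}, $u_{ij}(t_0)\ge ct_0^{-n\vartheta}$ on a fixed fraction of $B_{Ct_0^\vartheta}$, for every $t_0$. So the same lemma gives $\{0\}\times(0,\infty)\subset P$.

\smallskip
\noindent\emph{Step 3: the sign of $\hat z$ is independent of time.} Let $Q\subset P$ be compact. As in \eqref{ell}, it follows from \eqref{logt} that, along a diagonal subsequence,
\begin{equation}\label{ellt}
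\lim_{l\to\infty}\lim_{j\to\infty}4^l\iint_{Q\cap\{2^{-l}<z_j<2^{1-l}\}}e_j=0 .
\end{equation}
We have $\partial_tS_l(z_j)=\dv(S_l'(z_j)\tau_j)-S_l''(z_j)e_j$. By \eqref{ellt} and \eqref{point}, both $S_l'(z_j)\tau_j$ and $S_l''(z_j)e_j$ tend to zero in $L^1(Q)$ in the iterated limit. So $\partial_t\one_{\{\hat z>0\}}=0$ in $P$. Each vertical section of $P$ is an interval. Hence there is $E\subset\R^n$ such that, up to a null set,
\[
\{\hat z>0\}=P\cap(E\times(0,\infty)).
\]

\smallskip
\noindent\emph{Step 4: conclusion.} Choose $r>0$ and a smooth function $\Theta$, vanishing near $0$, with $\Theta(\hat\rho)=1$ on $B_r\times[1,2]$. By \eqref{key} and \eqref{ellt}, the field $\one_E\nabla\Theta(\hat\rho(t_0))$ is curl free for a.e. $t_0\in(1,2)$. Fix such a $t_0$, put $\theta=\Theta(\hat\rho(t_0))$, and write $\one_E\nabla\theta=\nabla v$. Since $n\ge2$, we can take $v\in W^{1,p}(\R^n)$ with compact support. On $B_r$ we have $\theta=1$, and $v$ equals a constant $v_0$.

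Now $\nabla v=0$ outside $E$ and $\nabla(\theta-v)=0$ in $E$. By \eqref{cont}, the integrals
\[
\int\hat z^-(t)\,v\,dx\qquad\text{and}\qquad\int\hat z^+(t)\,(\theta-v)\,dx
\]
do not depend on $t$. By \eqref{FS}, they equal $m_0v_0$ and $m_0(1-v_0)$ for small $t$, and they tend to zero as $t\to\infty$. Adding them gives $m_0=0$.
\end{proof}

\section{Non-uniqueness for $p>4$}\label{non}

In this section $p>4$ and $\kappa=0$. We construct the two solutions and their fluxes first, and define the operator afterwards.

\subsection{Insulating laminates}

A \emph{state} is a quadruple $Z=(\xi,\eta,\sigma,\tau)\in(\R^n)^4$. It stands for the value of $(\nabla u_2,\nabla z,\sigma_2,\tau)$ at a point. Two states are \emph{compatible} if, for some unit vector $\nu$, the first two components of their difference are parallel to $\nu$ and the last two are orthogonal to $\nu$. For a set $\cK$ of states, put $\cK^{(0)}=\cK$. Let $\cK^{(i+1)}$ be the union of the segments joining compatible states of $\cK^{(i)}$. The \emph{lamination hull} is $\cK^{lc}=\bigcup_i\cK^{(i)}$. Compatibility is invariant under translations, so all these sets are open when $\cK$ is open.

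Let $\cG_L$ be the open set of states with $\xi\ne0$ and
\[
|\xi|^{p}+|\xi|^{2-p}|\sigma|^2<L\,\sigma\cdot\xi,\qquad |\xi|^{p-2}|\eta|^2+|\xi|^{2-p}|\tau|^2<L\,\tau\cdot\eta .
\]
When $|\eta|/|\xi|$ is small, such a state is produced by an operator satisfying \eqref{SC}; see Lemma \ref{interp}. The next lemma shows that mixtures of these states allow a large component of $\eta$ across $\xi$ with almost no flux in that direction. The constant $L$ does not depend on how large this component is.

\begin{lemma}\label{laminate}
There is $m=m(p)$ such that, for every $L_0\ge1$, there is $L$ with the following property. Let $\xi\ne0$ and $\sigma=|\xi|^{p-2}\xi$, and let $\xi,\eta,\tau$ lie in a plane. Suppose that, for some $a>0$ and $B\ge1$,
\begin{equation}\label{macro}
\tau\cdot\eta=a^2|\xi|^p,\qquad |\tau|\le L_0a|\xi|^{p-1},\qquad |\xi\cdot\eta|\le L_0a|\xi|^2,\qquad |\eta|\le Ba|\xi| .
\end{equation}
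Then $(\xi,\eta,\sigma,\tau)$ belongs to the lamination hull of
\[
\big\{(\xi',\eta',\sigma',\tau')\in\cG_L:\ |\xi'|<L|\xi|,\ \ |\eta'|<LaB^m|\xi'|\big\}.
\]
\end{lemma}

\begin{proof}
Constants depend only on $p$ and $L_0$. The set $\cG_L$ and compatibility are preserved if we multiply $(\xi,\eta)$ by $r$ and $(\sigma,\tau)$ by $r^{p-1}$, or if we multiply $(\eta,\tau)$ by $r$. So we may assume $|\xi|=a=1$. In an orthonormal basis $(\mathbf t,\mathbf n)$ of the plane,
\[
\xi=\sigma=\mathbf t,\qquad \eta=\alpha_0\mathbf t+b_0\mathbf n,\qquad \tau=\beta_0\mathbf t+d_0\mathbf n,
\]
where $|\alpha_0|,|\tau|\le L_0$ and $0\le b_0\le B$. If $b_0\le1$, the state itself lies in the required set. Assume $b_0>1$.

\smallskip
\noindent\emph{Step 1: a first splitting.} There are numbers with
\[
\alpha_1+\alpha_2=2\alpha_0,\quad \beta_1+\beta_2=2\beta_0,\quad \alpha_1\beta_1>0,\quad\alpha_2\beta_2>0,\quad \alpha_1\beta_1+\alpha_2\beta_2<2 .
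\]
If $\alpha_0\beta_0\ne0$, take $\alpha_2=\delta\operatorname{sign}\beta_0$ and $\beta_1=\delta\operatorname{sign}\alpha_0$ with $\delta$ small. If $\alpha_0=0$, take $\alpha_{1,2}=\pm\delta$ and $\beta_{1,2}=\beta_0\pm(|\beta_0|+1)$. The case $\beta_0=0$ is symmetric. By compactness of $[-L_0,L_0]^2$, the numbers can be taken bounded, with the strict inequalities holding uniformly.

Put $d_1=(2-\alpha_1\beta_1-\alpha_2\beta_2)/(2b_0)\simeq1/b_0$. Keep $\xi$ and $\sigma$, and define
\[
\eta_1=\alpha_1\mathbf t+2b_0\mathbf n,\quad \tau_1=\beta_1\mathbf t+d_1\mathbf n,\qquad \eta_2=\alpha_2\mathbf t,\quad \tau_2=2\tau-\tau_1 .
\]
The given state is the midpoint of these two states. Since $\tau_1\cdot\eta_1+\tau_2\cdot\eta_2=2=2\tau\cdot\eta$, we have $(\tau_1-\tau_2)\cdot(\eta_1-\eta_2)=0$, so they are compatible. The second state lies in $\cG_L$, with $|\eta_2|\le C$. It remains to split the first.

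\smallskip
\noindent\emph{Step 2: the Koch step.} From now on write $\eta=\alpha_1\xi+\eta^0$ and $\tau=\beta_1\sigma+\tau^0$, and describe states by $[\xi,\eta^0,\sigma,\tau^0]$. This linear change of variables preserves compatibility. For $g,b,d>0$ and an orthonormal pair $(\mathbf t,\mathbf n)$, put
\[
W(g,b,d;\mathbf t,\mathbf n)=[g\mathbf t,\ b\mathbf n,\ g^{p-1}\mathbf t,\ d\mathbf n],\qquad \cR=g^{p-2}b/d .
\]
Such a state lies in $\cG_L$ if $\cR\simeq1$. We start from $W(1,2b_0,d_1;\mathbf t,\mathbf n)$, for which $\cR\simeq b_0^2$.

Let $\mathbf t_\pm=(\mathbf t\pm\mathbf n)/\sqrt2$ and $\mathbf n_\pm=(\mathbf n\mp\mathbf t)/\sqrt2$. Then $W$ is the midpoint of
\[
W_\pm=[g\mathbf t,\ \sqrt2\,b\,\mathbf n_\pm,\ \sqrt2\,g^{p-1}\mathbf t_\pm,\ d\mathbf n],
\]
and these two states are compatible, with $\nu=\mathbf t$. Let $N$ be a large constant, and suppose $\cR\ge3N$. Put
\[
f=2^{-(p-4)/4}\in(0,1),\qquad g'=\frac g{\sqrt2},\qquad d'=\frac d{\sqrt2},\qquad b'=\frac bf\Big(\sqrt2-\frac{(1-f)N}\cR\Big).
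\]
Since $g\mathbf t=g'(\mathbf t_\pm\mp\mathbf n_\pm)$ and $d\mathbf n=d'(\mathbf n_\pm\pm\mathbf t_\pm)$, we have
\[
W_\pm=f\,W(g',b',d';\mathbf t_\pm,\mathbf n_\pm)+(1-f)Y_\pm,
\]
where
\[
Y_\pm=\Big[g'\Big(\mathbf t_\pm\mp\frac{\mathbf n_\pm}{1-f}\Big),\ \ Ndg^{2-p}\mathbf n_\pm,\ \ \frac{\sqrt2g^{p-1}-f(g')^{p-1}}{1-f}\,\mathbf t_\pm,\ \ d'\Big(\mathbf n_\pm\pm\frac{\mathbf t_\pm}{1-f}\Big)\Big].
\]
The two states in this splitting are compatible, with $\nu=\mathbf n_\pm$.

For $Y_\pm$ we have $|\xi|\simeq g$, $|\sigma|\simeq g^{p-1}$, $\sigma\cdot\xi\simeq g^p$ and $\sigma\cdot\eta^0=0$. Hence, with constants independent of $N$,
\[
\tau\cdot\eta=\alpha_1\beta_1\,\sigma\cdot\xi+\alpha_1\,\tau^0\cdot\xi+\tau^0\cdot\eta^0\ge cg^p-Cdg+cNd^2g^{2-p}.
\]
Fix $N$ so large that the right-hand side is at least $\frac c2(g^p+d^2g^{2-p})$. Since $|\eta|\le C(g+dg^{2-p})$ and $|\tau|\le C(g^{p-1}+d)$, we get $Y_\pm\in\cG_L$ for a fixed $L$.

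\smallskip
\noindent\emph{Step 3: iteration.} We have $b\le b'\le\sqrt2\,b/f$. So the new ratio $\cR'=(g')^{p-2}b'/d'$ satisfies
\begin{equation}\label{gain}
2^{(3-p)/2}\cR\le\cR'\le2^{-(p-4)/2}f^{-1}\cR=f\,\cR .
\end{equation}
The ratio decreases precisely because $p>4$. Repeat Step 2 until $\cR<3N$. Then $\cR\simeq1$, so the last states lie in $\cG_L$. The number of steps is at most $C+2\log b_0/\log(1/f)$. At each step $g$ decreases, and $b/g$ grows by a factor of at most $2/f$. For $Y_\pm$ we have $|\eta^0|=Nb/\cR\le b$. Thus all final states satisfy $|\xi|\le C$ and $|\eta|\le Cb_0^m|\xi|$, where $m=1+2\log(2/f)/\log(1/f)$.
\end{proof}

In the next statement, $\Omega$ is an open subset of $\R^n$ or of $\R^n\times(0,\infty)$. In the first case time derivatives are omitted.

\begin{proposition}\label{realize}
For every $L_0$ there is $\eps_0>0$ with the following property. Let $\bar u,\bar z,\bar\tau$ be smooth in $\Omega$, with $\bar z\ne0$, and put $\bar\sigma=|\nabla\bar u|^{p-2}\nabla\bar u$. Assume that $\bar\sigma\one_\Omega$ is locally integrable. Suppose that, at each point of $\Omega$, the state $(\nabla\bar u,\nabla\bar z,\bar\sigma,\bar\tau)$ satisfies the hypotheses of Lemma \ref{laminate} with $aB^m\le\eps_0$.

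Then there are continuous functions $v_1,v_2$ and fields $f_1,f_2$, all vanishing outside $\Omega$, and an operator $A=\nabla_yF$ satisfying \eqref{SC}, such that
\begin{gather*}
\partial_tv_i=\dv f_i,\qquad |v_1|+|v_2|\le|\bar z|/2,\qquad |\nabla v_i|^{p-1}+|f_i|\le C|\bar\sigma|,\\
A(\cdot,\nabla(\bar u+\bar z+v_1))=\bar\sigma+\bar\tau+f_1,\qquad A(\cdot,\nabla(\bar u+v_2))=\bar\sigma+f_2\qquad\text{a.e. in }\Omega .
\end{gather*}
The equations for $v_i$ hold in the whole space. In the time-dependent case, $\int v_i\,dx=0$ for all $t$.
\end{proposition}

\begin{proof}
Cover almost all of $\Omega$ by disjoint balls, compactly contained in $\Omega$, on each of which $g\le|\nabla\bar u|\le2g$ for some $g>0$. By Lemma \ref{laminate}, on such a ball the state lies in the hull of the bounded open set
\[
\cK=\{Z\in\cG_L:\ |\xi|<2Lg,\ |\eta|<L\eps_0|\xi|\}.
\]
Apply Lemma \ref{convint} on each ball. Choose the uniform norms of the scalar perturbations to be at most $\min|\bar z|/4$, and so small that they are summable in $L^\infty$ and in $L^\infty_tL^1_x$. Let $(u,z,\sigma,\tau)$ be the sum of the limits. Its gradients and fluxes are dominated by $C|\nabla\bar u|$ and $C|\bar\sigma|$, so the linear equations pass to the limit. Put $v_2=u$, $v_1=u+z$, $f_2=\sigma$ and $f_1=\sigma+\tau$.

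If $L\eps_0\le\eps_L$, Lemma \ref{interp} assigns a function $F$ to the perturbed state at a.e. point of $\Omega$, in a measurable way. Elsewhere put $F(y)=|y|^p/p$. The bounds for $D^2F$ imply \eqref{SC}.
\end{proof}

Below, $\omega=x/|x|$, $k\ge\max\{m,3\}$ is a fixed odd integer, and $\eps>0$ is small. Constants may depend on $k$, but not on $\eps$.

\subsection{Results for steady flows}

\begin{theorem}\label{nonsteady}
Let $4<p<n$, and let $U$ be the unit ball. There are an operator $A=\nabla_yF(x,y)$ satisfying \eqref{SC} and a number $M>0$ such that the Dirichlet problem for $-\dv A(x,\nabla u)=M\delta_0$ has two distinct positive solutions. Both are continuous in $\bar U\setminus\{0\}$, and both are renormalized solutions in the sense of \cite{DMOP}.
\end{theorem}

\begin{proof}
Let $\bar u=|x|^{-(n-p)/(p-1)}-1$, so that $-\dv\bar\sigma=M\delta_0$ for some $M>0$. Put
\[
\bar z=\eps\,\omega_n^k\,\bar u,\qquad \bar\tau=\eps\,\omega_n^k\,\bar\sigma .
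\]
The field $\bar\sigma$ is radial and $\omega_n^k$ is odd. Hence $\dv\bar\tau=0$ in $U$, including the origin.

Let $\Omega=U\cap\{x_n\ne0\}$. Since $\nabla\bar z=\eps\omega_n^k\nabla\bar u+\eps\bar u\nabla\omega_n^k$ and $\bar u\le C|x||\nabla\bar u|$, condition \eqref{macro} holds in $\Omega$ with
\[
a=\eps|\omega_n|^k,\qquad L_0=1,\qquad B=C/|\omega_n| .
\]
So $aB^m\le C\eps$, and Proposition \ref{realize} applies for small $\eps$. Put $u_1=\bar u+\bar z+v_1$ and $u_2=\bar u+v_2$. These functions solve the equation in the sense of distributions, and
\[
\bar u/2\le u_i\le2\bar u,\qquad |\nabla u_i|\le C|\nabla\bar u|,\qquad |u_1-u_2|\ge|\bar z|/2 .
\]
They are Lipschitz away from the origin, and their fluxes are $O(|x|^{1-n})$. Therefore the equation can be tested with any bounded $\varphi\in W_0^{1,p}(U)$ that belongs to $W^{1,r}$, $r>n$, near the origin. Since $u_i\to\infty$ at the origin, this gives \cite[Definition 2.13]{DMOP}. In particular, $u_1$ and $u_2$ satisfy Definition \ref{sol}.
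\end{proof}

\subsection{Results for fundamental solutions}

\begin{theorem}\label{nonfund}
Let $p>4$ and $n\ge2$. There is an operator $A=\nabla_yF(x,t,y)$ satisfying \eqref{SC} for which \eqref{par} has two distinct fundamental solutions with the same mass. Both lie between two positive multiples of a Barenblatt solution.
\end{theorem}

\begin{proof}
Let $y=x/t^\vartheta$ and $r=|y|$. For a suitable $c_*>0$, Barenblatt's solution
\[
\bar u=c_*t^{-n\vartheta}(1-r^{p'})_+^{(p-1)/(p-2)}
\]
has flux $\bar\sigma=-\vartheta\,\bar u\,x/t$. For $0<r<1$, define
\[
h=\frac{r^{p'}}{1-r^{p'}},\qquad f=r^{k/2}(1-r^{p'})^k,\qquad \varrho=\frac{rf'}f=k\Big(\frac12-p'h\Big),\qquad \phi=\frac1{2(n-1)p'h}.
\]
Put $\mathbf e=e_n-\omega_n\omega$, so that $|\mathbf e|^2=1-\omega_n^2$, and
\[
W=r\Big[1+\phi\big((k+1)(1-\omega_n^2)-(n-1)\omega_n^2\big)\Big]\omega-r\big[(n+\varrho)\phi+r\phi'\big]\omega_n\mathbf e .
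\]
Let
\[
\bar z=\eps\,t^{-n\vartheta}f(r)\,\omega_n^k,\qquad \bar\tau=-\vartheta\,t^{\vartheta-1}\,\bar z\,W\qquad\text{for }r<1,
\]
and extend both by zero. They are continuous for $t>0$.

With $\Phi=r^nf\phi$ and the tangent field $Y=\omega_n^{k+1}\mathbf e$ on the unit sphere $S$, we have
\[
f\omega_n^k\,(W-y)=r^{1-n}\big[\Phi\,(\operatorname{div}_SY)\,\omega-r\Phi'\,Y\big].
\]
This field is divergence free in $y$. It follows that $\bar z_t=\dv\bar\tau$.

We check \eqref{macro} in $\Omega=\{0<r<1,\ \omega_n\ne0\}$. By self-similarity, it suffices to take $t=1$. All the vectors lie in the plane of $\omega$ and $\mathbf e$, and
\[
\nabla\bar z=\frac{\bar z}r\Big(\varrho\,\omega+\frac k{\omega_n}\mathbf e\Big),\qquad |\nabla\bar u|^{p-2}\simeq\frac{r^2}h .
\]
Using $rh'=p'h(1+h)$, we compute
\[
\frac{\bar\tau\cdot\nabla\bar z}{k\vartheta\bar z^2}
=(1-\omega_n^2)\Big[\frac{n-\frac12-p'}{2(n-1)p'h}-\frac12+p'h\Big]+\omega_n^2\,\frac{(\frac12-p'h)^2}{p'h}.
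\]
Since $p'<4/3$ and $n\ge2$, we have $2(n-\frac12-p')/(n-1)>\frac13>\frac14$. So the square bracket is positive, and comparable to $(1+h)^2/h$. With
\[
Q=(1-\omega_n^2)(1+h)^2+\omega_n^2\Big(\frac12-p'h\Big)^2,
\]
we get $\bar\tau\cdot\nabla\bar z\simeq\bar z^2Q/h$, that is, $a|\nabla\bar u|\simeq|\bar z|\sqrt Q/r$.

The radial component of $W$ equals $r[(1-\omega_n^2)(1+(k+1)\phi)-\omega_n^2\varrho/(kp'h)]$. Hence
\[
|W|\le Cr\sqrt Q/h,\qquad |\varrho|+|\mathbf e|\le C\sqrt Q .
\]
These bounds give \eqref{macro} with $L_0=C$ and $B=C/|\omega_n|$. Finally, since $k\ge3$,
\[
a\le C\eps\,|\omega_n|^k\,r^{k/2-p'}(1-r^{p'})^{k-1-1/(p-2)}\le C\eps|\omega_n|^k,\qquad |\bar z|\le C\eps\,\bar u .
\]

For small $\eps$, Proposition \ref{realize} applies. The functions $u_1=\bar u+\bar z+v_1$ and $u_2=\bar u+v_2$ are continuous weak solutions of \eqref{par}. They satisfy $\bar u/2\le u_i\le2\bar u$ and $|u_1-u_2|\ge|\bar z|/2$. Both have the mass of $\bar u$, because $\bar z$ is odd in $x_n$ and $\int v_i\,dx=0$.
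\end{proof}

\appendix
\section{Auxiliaries}

The first lemma is a standard convex integration argument (cf. \cite{MS}); we give the proof for our system. A \emph{perturbation} in an open set is a smooth, compactly supported quadruple $(u,z,\sigma,\tau)$ with $u_t=\dv\sigma$ and $z_t=\dv\tau$. Its state is $(\nabla u,\nabla z,\sigma,\tau)$. In the time-dependent case, it automatically satisfies $\int u\,dx=\int z\,dx=0$.

\begin{lemma}\label{convint}
Let $\cK$ be a bounded open set of states, $B$ a ball in $\R^n$ or $\R^{n+1}$, $Z:B\to\cK^{lc}$ a continuous map, and $\delta>0$. There are perturbations in $B$, with states $Z_j$ and with $|u_j|+|z_j|\le\delta$, such that $u_j,z_j$ converge uniformly and $Z+Z_j$ converges boundedly a.e. to a map with values in $\cK$.
\end{lemma}

\begin{proof}
Suppose that at some point $Z=\theta Z'+(1-\theta)Z''$, where $Z',Z''\in\cK^{(i)}$ and $Z'-Z''=(\alpha\nu,\alpha'\nu,\varsigma,\varsigma')$ with $\varsigma,\varsigma'\perp\nu$. Take a smooth periodic $h$ with $-\theta\le h''\le1-\theta$, such that $h''$ equals one of the two bounds outside a small part of the period. Take a cut-off function $0\le\zeta\le1$ that equals $1$ on most of a small ball around the point. With $\Theta=\eps^2\zeta\,h(x\cdot\nu/\eps)$, put
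\[
u=\alpha\,\partial_\nu\Theta,\qquad \sigma=(\partial_\nu^2\Theta)\,\varsigma+(\alpha\Theta_t-\partial_\varsigma\partial_\nu\Theta)\,\nu .
\]
Define $(z,\tau)$ in the same way from $(\alpha',\varsigma')$. This is a perturbation with $|u|+|z|=O(\eps)$, and its state is $\zeta h''(Z'-Z'')+O(\eps)$. If the ball and $\eps$ are small, the new state lies in the open set $\cK^{(i+1)}$ on the whole ball, and in $\cK^{(i)}$ on most of it.

Now use finitely many disjoint balls and induction on $i$. In any open subset of $B$, we obtain a perturbation, with $u$ and $z$ as small as we like, after which the state lies in $\cK^{lc}$ everywhere and in $\cK$ on a compact set of at least half the measure. Repeat this in the complement of that compact set, and so on, with summable bounds for $u$ and $z$. At almost every point the state is changed only finitely many times. The states stay in the convex hull of $\cK$, which is bounded.
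\end{proof}

The second lemma produces an operator with two prescribed values.

\begin{lemma}\label{interp}
Let $p>2$. For every $L$ there are $\eps_L,c,C>0$ with the following property. To each state in $\cG_L$ with $|\eta|\le\eps_L|\xi|$ one can assign, continuously, a function $F\in C^2(\R^n)$ such that
\[
c|y|^{p-2}I\le D^2F(y)\le C|y|^{p-2}I,\qquad \nabla F(0)=0,\qquad \nabla F(\xi)=\sigma,\qquad \nabla F(\xi+\eta)=\sigma+\tau .
\]
\end{lemma}

\begin{proof}
By scaling, assume $|\xi|=1$. The symmetric matrices
\[
M_1=\frac{\sigma\otimes\sigma}{\sigma\cdot\xi}+I-\xi\otimes\xi,\qquad M_2=\frac{\tau\otimes\tau}{\tau\cdot\eta}+I-\frac{\eta\otimes\eta}{|\eta|^2}
\]
satisfy $M_1\xi=\sigma$ and $M_2\eta=\tau$. Their eigenvalues are bounded above and below in terms of $L$.

Given $\delta>0$, choose smooth logarithmic cut-off functions $\chi_1,\chi_2$ with values in $[0,1]$ and $|r\chi_i'|+|r^2\chi_i''|\le\delta$. We take $\chi_1=1$ on $[1/2,2]$, with support in $[1/R,R]$, and $\chi_2=1$ on $[0,\eps_L]$, with support in $[0,1/2]$. This is possible for $R$ large and $\eps_L$ small. Let $F_0$ be a radial $C^2$ function that equals $|y|^2/2$ for $1/R\le|y|\le R$ and has $D^2F_0\simeq|y|^{p-2}I$. Put
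\[
F(y)=F_0(y)+\tfrac12\chi_1(|y|)\,y\cdot(M_1-I)y+\tfrac12\chi_2(|y-\xi|)\,(y-\xi)\cdot(M_2-M_1)(y-\xi).
\]
For $1/R\le|y|\le R$, the matrix $D^2F$ is a convex combination of $I,M_1,M_2$, up to an error $O(\delta)$. Elsewhere $F=F_0$. For small $\delta=\delta(L)$, all the stated properties follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi, Convex integration and the $L^p$ theory of elliptic equations, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 7 (2008), 1--50.

\bibitem{ABHI} E. Aulisa, L. Bloshanskaya, L. Hoang and A. Ibragimov, Analysis of generalized Forchheimer flows of compressible fluids in porous media, \emph{J. Math. Phys.} 50 (2009), 103102.

\bibitem{B6} P. B\'enilan, L. Boccardo, T. Gallou\"et, R. Gariepy, M. Pierre and J. L. V\'azquez, An $L^1$-theory of existence and uniqueness of solutions of nonlinear elliptic equations, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 22 (1995), 241--273.

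\bibitem{BVN} M.-F. Bidaut-V\'eron and Q.-H. Nguyen, Stability properties for quasilinear parabolic equations with measure data, arXiv:1409.1518.

\bibitem{BG} L. Boccardo and T. Gallou\"et, Non-linear elliptic and parabolic equations involving measure data, \emph{J. Funct. Anal.} 87 (1989), 149--169.

\bibitem{BGO} L. Boccardo, T. Gallou\"et and L. Orsina, Existence and uniqueness of entropy solutions for nonlinear elliptic equations with measure data, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 13 (1996), 539--551.

\bibitem{BM} L. Boccardo and F. Murat, Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations, \emph{Nonlinear Anal.} 19 (1992), 581--597.

\bibitem{BRVV} V. B\"ogelein, F. Ragnedda, S. Vernier Piro and V. Vespri, Moser--Nash kernel estimates for degenerate parabolic equations, \emph{J. Funct. Anal.} 272 (2017), 2956--2986.

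\bibitem{CH} E. Celik and L. Hoang, Generalized Forchheimer flows in heterogeneous porous media, arXiv:1509.01317.

\bibitem{CHIK} E. Celik, L. Hoang, A. Ibragimov and T. Kieu, Fluid flows of mixed regimes in porous media, \emph{J. Math. Phys.} 58 (2017), 023102.

\bibitem{CT} M. Colombo and R. Tione, Non-classical solutions of the $p$-Laplace equation, arXiv:2201.07484.

\bibitem{DMOP} G. Dal Maso, F. Murat, L. Orsina and A. Prignet, Renormalized solutions of elliptic equations with general measure data, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 28 (1999), 741--808.

\bibitem{DKM} C. De Filippis, T. Kuusi and G. Mingione, Nonlinear Calder\'on--Zygmund theorems, arXiv:2612.00590.

\bibitem{DB} E. DiBenedetto, \emph{Degenerate Parabolic Equations}, Springer, New York, 1993.

\bibitem{DGV} E. DiBenedetto, U. Gianazza and V. Vespri, \emph{Harnack's Inequality for Degenerate and Singular Parabolic Equations}, Springer, New York, 2012.

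\bibitem{DHM} G. Dolzmann, N. Hungerb\"uhler and S. M\"uller, Uniqueness and maximal regularity for nonlinear elliptic systems of $n$-Laplace type with measure valued right hand side, \emph{J. Reine Angew. Math.} 520 (2000), 1--35.

\bibitem{GIS} L. Greco, T. Iwaniec and C. Sbordone, Inverting the $p$-harmonic operator, \emph{Manuscripta Math.} 92 (1997), 249--258.

\bibitem{HK} L. Hoang and T. Kieu, Global estimates for generalized Forchheimer flows of slightly compressible fluids, arXiv:1502.04732.

\bibitem{HKP} L. T. Hoang, T. T. Kieu and T. V. Phan, Properties of generalized Forchheimer flows in porous media, arXiv:1405.6964.

\bibitem{KaVa} S. Kamin and J. L. V\'azquez, Fundamental solutions and asymptotic behaviour for the $p$-Laplacian equation, \emph{Rev. Mat. Iberoamericana} 4 (1988), 339--354.

\bibitem{KV} S. Kichenassamy and L. V\'eron, Singular solutions of the $p$-Laplace equation, \emph{Math. Ann.} 275 (1986), 599--615.

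\bibitem{Moser} J. Moser, On Harnack's theorem for elliptic differential equations, \emph{Comm. Pure Appl. Math.} 14 (1961), 577--591.

\bibitem{MS} S. M\"uller and V. \v Sver\'ak, Convex integration for Lipschitz mappings and counterexamples to regularity, \emph{Ann. of Math. (2)} 157 (2003), 715--742.

\bibitem{Murat} F. Murat, Compacit\'e par compensation, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 5 (1978), 489--507.

\bibitem{PS} J.-T. Park and P. Shin, Regularity estimates for singular parabolic measure data problems with sharp growth, arXiv:2004.03889.

\bibitem{Serrin} J. Serrin, Pathological solutions of elliptic differential equations, \emph{Ann. Scuola Norm. Sup. Pisa (3)} 18 (1964), 385--387.

\bibitem{Trudinger} N. S. Trudinger, On Harnack type inequalities and their application to quasilinear elliptic equations, \emph{Comm. Pure Appl. Math.} 20 (1967), 721--747.

\bibitem{Whitney} H. Whitney, A function not constant on a connected set of critical points, \emph{Duke Math. J.} 1 (1935), 514--517.

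\end{thebibliography}

\end{document}
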